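\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\ee}{\mathsf e}
\newcommand{\bb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\overset{*}{\rightharpoonup}}
\newcommand{\av}[1]{\langle #1\rangle}
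\newcommand{\low}{\mathbf 1_{|k|\leq t}}
\begin{document}
\title{Inviscid damping in every rearrangement class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which distributions of bounded vorticity can relax, under the two-dimensional Euler equations, to a given monotone shear or circular flow whose vorticity is Gevrey and locally constant near the boundary. A rearrangement class contains a Yudovich solution converging weakly to such a flow if and only if no convex Casimir forbids it. The class need not be small or contain a continuous function, and the equilibrium need not be stable. Moreover, every continuous Young measure with the right mean arises as the limit of a solution. In particular, every bounded function on an annulus has a rearrangement that is completely mixed by its own flow. Near Couette flow, the data with non-precompact orbits become dense in each nonconstant class as the amplitude tends to zero.
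\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be either the periodic channel $\T\times(0,1)$, where $\T=\R/2\pi\Z$, or the annulus between two concentric circles. An ideal fluid in $\Omega$ obeys the Euler equations
\[
 \partial_tu+(u\cdot\nabla)u+\nabla P=0,\qquad \diver u=0,\qquad u\text{ tangent to }\partial\Omega .
\]
By Yudovich's theorem \cite{Yud}, data with bounded vorticity $\omega=\operatorname{curl}u$ have unique global solutions. The energy, the two boundary circulations and the Casimirs $\int_\Omega H(\omega)$ are constant in time. Thus $\omega(t)$ stays in a fixed rearrangement class $\mathcal R(g)$, the set of functions with the same distribution as a given $g\in L^\infty(\Omega)$.

These classes are not weakly closed, and a solution may leave its class at infinite time by developing finer and finer oscillations. This is expected to be the rule; see \cite{DE} and \cite[Conjecture~4.5]{Elg}.

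\begin{conjecture}[\v Sver\'ak \cite{Sve}, Shnirelman \cite{Shn}]
The orbit of a generic bounded vorticity is not precompact in $L^2$, whereas every weak limit of an orbit as $t\to\infty$ has a precompact orbit.
\end{conjecture}

Behind this conjecture lies a more basic question: which end states can be reached from a given class? Convex Casimirs cannot increase in a weak limit. Enciso, Fern\'andez and Nualart \cite{EFN} used this obstruction to show that no nonzero equilibrium attracts all nearby data with its energy and circulations. For the isolated equilibria they construct, they left open whether data of larger enstrophy can return. In the opposite direction, the damping theorems of \cite{BM,IJ1,IJ2,MZ} concern Gevrey vorticities. They say nothing about a class without smooth members, such as that of a function whose essential range has a gap.

We show that, for a large family of symmetric equilibria, the convex Casimirs give the complete answer, whatever the class. We do not prove either half of the conjecture, and the equilibria of \cite{EFN} are not among those we treat.

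\subsection{Statement of the main results}

For $0<s<1$, we write $f\in\G^s$ if $|\partial^\beta f|\leq C^{|\beta|+1}|\beta|!^{1/s}$ for all $\beta$. A family is bounded in $\G^s$ if one constant $C$ serves for all its members. A shear flow in the channel, or a circular flow in the annulus, will be called \emph{admissible} if it has two properties. First, its horizontal (respectively, angular) velocity has nonvanishing derivative up to the boundary. Second, its vorticity belongs to $\G^{s_*}$ for some $s_*\in(4/5,1)$ and is locally constant near $\partial\Omega$. Couette flow and the non-rigid Taylor--Couette flows are examples. No spectral condition is imposed.

\begin{theorem}\label{thm:main}
Let $u_*$ be an admissible flow with vorticity $\omega_*$, and let $g\in L^\infty(\Omega)$. The following are equivalent.
\begin{enumerate}
\item $\int_\Omega H(\omega_*)\leq\int_\Omega H(g)$ for every convex $H:\R\to\R$.
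\item Some Yudovich solution with vorticity in $\mathcal R(g)$ has $\omega_*$ in the weak-$*$ closure of its vorticity orbit.
\item For every $\eps>0$ there is a Yudovich solution with vorticity in $\mathcal R(g)$, and with the energy and circulations of $u_*$, such that $\omega(t)\wto\omega_*$ as $t\to\infty$ and
\begin{equation}\label{rate}
 \|u(t)-u_*\|_{L^2}\leq\frac{\eps}{1+t}\qquad\text{for all }t\geq0 .
\end{equation}
\end{enumerate}
Unless $\omega_*\in\mathcal R(g)$, the orbit in \textup{(iii)} is not precompact in $L^2$.
\end{theorem}

Condition (i) says that $\omega_*$ lies in the weak-$*$ closure of $\mathcal R(g)$ \cite{Ryff}. By Jensen's inequality, it always holds when $\omega_*$ is the mean of $g$. This gives the following consequence.

\begin{corollary}\label{cor:mix}
Let $g\in L^\infty(\Omega)$ have mean $c$, with $c\neq0$ if $\Omega$ is the channel. There is a Yudovich solution with vorticity in $\mathcal R(g)$ such that $\omega(t)\wto c$. In particular, on an annulus, every nonconstant rearrangement class contains an orbit that is not precompact in $L^2$.
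\end{corollary}

The weak limit records only the local average of the vorticity. The local distribution of its values is described by a Young measure, which is the object that the statistical theories of Miller \cite{Mil} and Robert and Sommeria \cite{RS} seek to predict. It can be prescribed as well.

\begin{theorem}\label{thm:young}
Let $u_*$ be admissible, and let $(\nu_X)_{X\in\Omega}$ be probability measures on a fixed bounded interval. Assume that $\nu_X$ is weakly continuous in $X$, is constant along the streamlines of $u_*$, and has mean $\omega_*(X)$. For every $\eps>0$ there is a Yudovich solution with the energy and circulations of $u_*$ which satisfies \eqref{rate} and
\[
 H(\omega(t))\wto\int H\,d\nu_X\qquad\text{as }t\to\infty,\quad\text{for every }H\in C(\R).
\]
\end{theorem}

Here the streamlines are the horizontal lines or the concentric circles. The solutions in these two theorems oscillate already at the initial time. Our last result shows that mixing data can also be found close to any prescribed configuration, provided that the background shear dominates.

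\begin{theorem}\label{thm:dense}
Let $u_c$ be an admissible flow with constant vorticity $c$, let $g\in L^\infty(\Omega)$ be nonconstant, and let $\eps>0$. For every sufficiently small $\delta>0$ there is $g'\in\mathcal R(g)$ with $\|g'-g\|_{L^2}<\eps$ and the following property. The Yudovich solution with initial vorticity $c+\delta g'$, and with the circulation of $u_c$ along a fixed boundary component, converges weakly to an admissible flow, and its vorticity orbit is not precompact in $L^2$.
\end{theorem}

\subsection{Previous results and related questions}

Bedrossian and Masmoudi \cite{BM} proved that small Gevrey perturbations of Couette flow converge weakly to shear flows. Their theorem was carried to the finite channel and to stable monotone flows by Ionescu and Jia \cite{IJ1,IJ2} and by Masmoudi and Zhao \cite{MZ}. He, Iyer and Zhao \cite{HIZ} have recently treated perturbations reaching the walls. Results of this kind, which apply to a full neighborhood of data, depend strongly on regularity. Deng and Masmoudi \cite{DM} found an instability below the Gevrey threshold, and Lin and Zeng \cite{LZ} found nonparallel equilibria near Couette flow at low Sobolev regularity. Rough damping solutions must therefore be specially selected, and Theorem~\ref{thm:main} says that the selection costs nothing at the level of the distribution.

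Relaxation of rough vorticity is known in two unbounded settings. Elgindi, Murray and Said \cite{EMS} obtained it for scale-invariant solutions in the plane. Guo and Luo \cite{GL} obtained it in the infinite channel, where the vorticity escapes to spatial infinity. Neither mechanism is available here.

Dolce and Drivas \cite{DD} studied the weak closure of a rearrangement class at fixed energy, and the maximally mixed equilibria in it, as candidates for end states. Theorems~\ref{thm:main} and~\ref{thm:young} show that all admissible flows in that closure are reached, with arbitrary continuous Young measures. A selection principle based on entropy or on maximal mixing can thus hold at most for typical data. For weak solutions on a finite time interval, a realization theorem for Young measures of the velocity is due to Sz\'ekelyhidi and Wiedemann \cite{SW}. Our solutions lie in the uniqueness class, and the Young measure is generated by a single orbit.

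\subsection{Ideas of the proofs}

A damping solution looks at late times like $\omega_*(y)+F(x-ty,y)$, where $y$ is the angular velocity of $u_*$. We prescribe the profile $F$ and solve backward from $t=\infty$, as Caglioti and Maffei \cite{CM} did for Landau damping. This cannot be done directly for a rough profile, because echoes amplify high frequencies in $y$. We use instead the fact that high frequencies along the streamlines are harmless. The main lemma says that one can add $a(z,y)\cos(qz)$ to the profile of a smooth damping solution while changing its velocity by only $O(q^{-1}(1+t)^{-1})$. Neither the old profile nor $a$ has to be small.

The proof of the lemma uses a Gevrey norm whose radius depends on time, with different weights for resonant and nonresonant modes. Both devices come from \cite{BM}. Uniformity in $q$ requires coordinates in which the new oscillations are straight, and derivatives across them scaled by $q^{-1}$, as in nonlinear geometric optics \cite{Gue}. In these coordinates we estimate the vorticity at the level of $H^{-1}$. The resonant modes are estimated separately, at the level of $H^{-2}$ and in the original coordinates, where the nonlinearity is a second derivative of the Reynolds stress. With the right ratio between the two norms, all couplings created by the profiles gain a power of $t$. This gain replaces smallness.

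We then add oscillations infinitely many times, in the manner of convex integration \cite{DS}, except that each iterate is an exact solution. Along with the profile we carry a field of probability measures which records the fluctuations still to be realized. Each step tilts these measures by a linear density, as in Eldan's stochastic localization \cite{Eld}, and their variance tends to zero. Finally, a theorem of Kellerer converts the inequalities in Theorem~\ref{thm:main}(i) into a continuous Young measure.

\subsection{Organization of the paper}

The lemma just described is proved in Section~\ref{sec:lemma} and iterated in Section~\ref{sec:construction}. Theorems~\ref{thm:main} and~\ref{thm:young} are deduced in Section~\ref{sec:ends}, and Theorem~\ref{thm:dense} in Section~\ref{sec:dense}. Section~\ref{sec:remarks} discusses the decay rate and the generic problem. Appendix~\ref{app:green} contains a bound for the Green function.

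\section{Superposition Lemma}\label{sec:lemma}

Fix an admissible flow $u_*$. Write the metric of $\Omega$ as $\mathsf m(r)(dx^2+dr^2)$, where $x\in\T$ and $r$ is the height, or minus the logarithm of the radius. We use as transverse coordinate the value $y$ of $\dot x$ for the flow $u_*$, which ranges over an open interval $I$. Set $\alpha=dr/dy$ and $\rho=\mathsf m\alpha$. After a reflection in $x$, these are positive functions in $\G^{s_*}(\overline I)$, and the area element is $\rho\,dx\,dy$.

All solutions in this section have the circulations of $u_*$. Let $f$ and $\phi$ denote $\omega-\omega_*$ and the stream function of $u-u_*$, written in the variables $z=x-ty$ and $y$, with $\phi=0$ at the lower end of $I$. The Euler equations become
\begin{equation}\label{euler}
 \rho f_t+\{\phi,\omega_*+f\}=0,\qquad
 L_t\phi:=\alpha\phi_{zz}+D(\alpha^{-1}D\phi)=\rho f,
\end{equation}
where $\{\phi,f\}=\phi_zf_y-\phi_yf_z$ and $D=\partial_y-t\partial_z$. We write $\av{\cdot}$ for the average in $z$, and $\xi=(k,\eta)\in\Z\times\R$ for the frequency dual to $(z,y)$.

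Fix $s_1\in(4/5,s_*)$. A smooth solution is \emph{regular, with exponent $s_0\in(4/5,s_1]$ and profile $F$}, if the following holds. For large $t$, the functions $f(t)$ are bounded in $\G^{s_0}$ and supported in a fixed compact subset of $\T\times I$, they converge to $F$, and $\av F=0$. For a positive integer $q$, put
\[
 p(\xi)=1+|\eta|+\dist(k,q\Z)+|k|/q .
\]

\begin{lemma}\label{lem:main}
There is an integer $k_0\geq1$, depending only on $u_*$ and $s_1$, with the following property. Let $u^0$ be a regular solution of period $2\pi/k_0$ in $x$, with exponent $s_0$ and profile $F^0$. Let $s\in(4/5,s_0)$, let $R>0$, and let $I_0\subset I$ be a compact interval. Suppose that $G\in\G^{s_*}$ has period $2\pi/k_0$ in $z$, is supported in $\T\times I_0$, and satisfies $\av G=0$ and
\[
 [G]_q:=\Big\|\frac q{|k|}\,p^2e^{2p^s}\widehat G\Big\|_{L^2}\leq R
\]
for some $q\geq1$. Then there is a regular solution $u$ of the same period, with exponent $s$ and profile $F^0+G$, such that
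\begin{equation}\label{close}
 \|u(t)-u^0(t)\|_{L^2}\leq\frac{C\,[G]_q}{q\,(1+t)}\qquad\text{for all }t\geq0 .
\end{equation}
The constant $C$ is independent of $q$ and $G$.
\end{lemma}

We will use two standard facts. Bounded sets of $\G^s$ are stable under products, composition, inversion of maps with Jacobian bounded below, and passage from a vector field to its flow over a bounded time \cite{Kom}. Also, an Euler solution whose vorticity is in $\G^s$ and locally constant near $\partial\Omega$ at one time is bounded in $\G^s$ on bounded time intervals; see \cite{KV} and \cite[Appendix~A]{IJ1}.

\subsection{The stream function and the nonlinearity}

For $h$ compactly supported in $\T\times I$, let $\K_th$ be the solution of $L_t\phi=h$ whose nonzero modes in $z$ vanish at both ends of $I$, and whose average vanishes near the lower end. If $\int h=0$, it is constant and has zero flux on each boundary component. In particular, $\phi=\K_t(\rho f)$ in \eqref{euler}. Set
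\[
 d(\xi)=1+|k|+|\eta-kt| .
\]

\begin{lemma}\label{lem:green}
Let $\chi_1,\chi_2\in\G^{s_*}$ have compact support in $I$. There is a constant $C$, independent of $t$ and $k$, such that
\[
 \big|\widehat{\chi_1\K_t(\chi_2h)}(k,\eta)\big|
 \leq C\int_\R e^{-|\eta-\eta'|^{s_*}/C}\,\frac{|\widehat h(k,\eta')|}{d(k,\eta')^2}\,d\eta' .
\]
\end{lemma}

Bounds of this type are due to Jia \cite{Jia}. A proof is given in Appendix~\ref{app:green}.

For a function $\psi(x,r)$, let $S_1=\psi_x\psi_r$, $S_2=\frac12(\psi_x^2-\psi_r^2)$ and $\Delta_0=\partial_x^2+\partial_r^2$. Then $\psi_x\Delta_0\psi=\partial_rS_1+\partial_xS_2$ and $\psi_r\Delta_0\psi=\partial_xS_1-\partial_rS_2$. The vorticity of $\psi$ is $\mathsf m^{-1}\Delta_0\psi$, and $\partial_r$ becomes $\alpha^{-1}D$ in the variables $(z,y)$. Writing the bracket in divergence form, we obtain
\begin{equation}\label{stress}
 \{\phi,f\}=\mathcal P_2S_1[\phi]+\partial_z\mathcal P_1S_2[\phi],\qquad
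 S_1[\phi]=\frac{\phi_zD\phi}{\alpha},\qquad
 S_2[\phi]=\frac12\Big(\phi_z^2-\frac{(D\phi)^2}{\alpha^2}\Big).
\end{equation}
Here $\mathcal P_j$ is a differential operator of order $j$ in $(\partial_z,D)$, with coefficients in $\G^{s_*}$ depending only on $y$.

Let $f^0,\phi^0$ correspond to $u^0$. We claim that, for large $t$,
\begin{equation}\label{old}
 t^2\phi^0(t)\text{ is bounded in }\G^{s_0}\text{ on compact subsets of }\T\times I .
\end{equation}
For $\phi^0-\av{\phi^0}$ this follows from Lemma~\ref{lem:green}, since $t\leq(1+|\eta|)d$ when $k\neq0$. Hence $\av{S_1[\phi^0]}=O(t^{-3})$ in $\G^{s_0}$. Averaging \eqref{euler} and using \eqref{stress}, we get $\partial_t\av{f^0}=O(t^{-3})$. As $\av{F^0}=0$, this gives $\av{f^0}=O(t^{-2})$, and \eqref{old} follows.

\subsection{Coordinates carried by the reference solution}

Enlarge $I_0$ so that $\T\times I_0$ contains the supports of $\omega_*'$ and of $f^0(t)$ for large $t$. Let $I_1\subset I$ be a compact interval containing $I_0$ in its interior. Choose cutoffs $\chi_0,\chi\in\G^{s_*}$, compactly supported in $I$, with $\chi_0=1$ near $I_1$ and $\chi=1$ near $\supp\chi_0$. From now on $t$ is large.

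Follow the trajectory of the field $\rho^{-1}\nabla^\perp(\chi_0\phi^0)$ that passes through $(z,y)$ at time $t$, where $\nabla^\perp=(-\partial_y,\partial_z)$. Let $Z(t,z,y)$ be the limit of its first coordinate. By \eqref{old}, this is a flow over a bounded interval in the time variable $1/t$, and $t(Z-z)$ is bounded in $\G^{s_0}$. The inverse of $(z,y)\mapsto(Z,y)$ therefore has the form
\[
 \Theta_t(z,y)=(z+\zeta(t,z,y),y),\qquad t\zeta\text{ bounded in }\G^{s_0},\qquad \supp\zeta\subset\T\times\supp\chi_0 .
\]
Its Jacobian is $J=1+\zeta_z$.

In the next three subsections, $u$ is any solution of period $2\pi/k_0$, on a compact time interval on which $f$ is bounded in $\G^{s_0}$ and supported in $\T\times I_1$. This makes all the norms below finite. Implicit constants do not depend on $u$, $q$ or $t$. Define
\[
 \tilde h=\rho(f-f^0),\qquad \tilde\varphi=\K_t\tilde h,\qquad
 g=(f-f^0)\circ\Theta_t,\qquad h=\rho Jg,\qquad \varphi=\tilde\varphi\circ\Theta_t .
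\]
In the new coordinates the velocity of $u^0$ has no $z$ component over $I_1$, because it transports $Z$. The difference of the two velocities is the Hamiltonian field of $\varphi$ for the area form $\rho J\,dz\,dy$. Thus
\begin{equation}\label{eq:g}
 g_t+b\cdot\nabla g+Vg_y+b\cdot\nabla(\omega_*+f^0\circ\Theta_t)=0,\qquad
 b=\frac{\chi}{\rho J}\nabla^\perp(\chi\varphi),\qquad V=\frac\chi\rho\,\phi^0_z\circ\Theta_t ,
\end{equation}
and $t^2V$ is bounded in $\G^{s_0}$. By the chain rule,
\begin{equation}\label{chain}
 \tilde\varphi_z\circ\Theta_t=J^{-1}\varphi_z,\qquad
 (D\tilde\varphi)\circ\Theta_t=D\varphi-J^{-1}\varphi_z\,D\zeta .
\end{equation}
Let $\nabla_t=(\partial_z,D)$. Changing variables in the Dirichlet form of $L_t$, we find
\begin{equation}\label{eq:ell}
 L_t\varphi+\nabla_t\cdot(E\nabla_t\varphi)=h ,
\end{equation}
where $\operatorname{diag}(\alpha,\alpha^{-1})+E$ is the matrix of the form $\alpha J^{-1}X_1^2+\alpha^{-1}J(X_2-J^{-1}X_1D\zeta)^2$. Since $D\zeta$ is bounded in $\G^{s_0}$, this form is uniformly positive and $E$ is bounded in $\G^{s_0}$. Moreover, $\chi=1$ on the support of $E$.

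\subsection{Weights}

Set $\kappa=5s/4\in(1,5/4)$ and
\[
 \lambda(t)=2-t^{-(\kappa-1)/2},\qquad A=e^{\lambda(t)p^s},\qquad
 \|a\|_\gamma=\|p^\gamma Aa\|_{L^2(\Z\times\R)} .
\]
The two parts of our norm are built from
\[
 n=d+t^{1/4},\qquad w_1=\frac{qt}{n},\qquad w_2=\frac{qt^{7/4}}{n^2},\qquad
 N_\gamma=\|w_1\widehat g\|_\gamma+\|\low\, w_2\widehat{\tilde h}\|_\gamma .
\]
We have $p\leq1+2|k|+|\eta|\lesssim td$ and $t|k|\leq d+|\eta|$. Consequently,
\begin{equation}\label{key}
 \frac{p}{tn}\lesssim\min\{1,pt^{-5/4}\}\leq t^{-\kappa}p^s,\qquad
 \frac{|k|}{d}\leq\min\{1,p/t\}\leq t^{-s}p^s .
\end{equation}

In convolutions we write $\xi=\xi'+\sigma$ with $\sigma=(l,\vartheta)$, and a prime on a weight denotes evaluation at $\xi'$. Then
\begin{equation}\label{tri}
 |p-p'|\leq p(\sigma),\qquad |d-d'|\leq d(\sigma)\leq1+|\vartheta|+2t|l|,\qquad t|l|\leq|\vartheta|+d+d' .
\end{equation}
The symbol $\ee$ stands for a kernel $Ce^{-|\sigma|^{s_0}/C}$, and $\ee_0$ for such a kernel restricted to $l=0$. Both may change from line to line. Since $A\leq A'A(\sigma)$ and $s<s_0$,
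\begin{equation}\label{young0}
 \|\ee*a\|_\gamma\lesssim\|a\|_\gamma .
\end{equation}
If $p(\sigma)\leq p'$, concavity gives $A\leq A'A(\sigma)^s$. The set $\{p\leq r\}$ has measure $O(r^3)$ uniformly in $q$. The Young and Cauchy--Schwarz inequalities therefore give, for each fixed $N$,
\begin{equation}\label{young}
 \Big\|\int_{p(\sigma)\leq p'}p(\sigma)^N|a_1(\sigma)|\,|a_2(\xi')|\,d\xi'\Big\|_\gamma\lesssim\|a_1\|_{-1}\|a_2\|_\gamma .
\end{equation}
Both estimates remain true if the weight $A$ on the left is replaced by $\max\{A,A'\}$ under the integral. We write $\preceq$ for an inequality that holds up to a factor $Cp(\sigma)^N$; for instance, $p\preceq p'\preceq p$. From \eqref{young} we also get
\begin{equation}\label{product}
 \|a_1*a_2\|_\gamma\lesssim\|a_1\|_{-1}\|a_2\|_\gamma+\|a_1\|_\gamma\|a_2\|_{-1} .
\end{equation}

The functions $\chi\rho J$, $\chi/(\rho J)$ and $\chi/J$ have the form $M_0(y)+t^{-1}M_1$, with $M_0,M_1$ compactly supported and bounded in $\G^{s_0}$. Multiplication by them is bounded for the weights $p^\gamma A$, $p^\gamma Ad$ and $p^\gamma Aw_1$. Indeed, by \eqref{tri} the ratios $d/d'$ and $n'/n$ cost a factor $t$ only when $l\neq0$.

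Finally, the change of coordinates is harmless on the modes $|k|\leq t$. For such $k$, and for any compactly supported $v$,
\begin{equation}\label{transfer}
 \big|\widehat{v\circ\Theta_t^{-1}}-\widehat v\big|\leq\frac{1+|k|}{t}\,\ee*|\widehat v|,\qquad
 \big|\widehat{\tilde h}-\widehat h\big|\leq\frac{1+|k|}{t}\,\ee*|\widehat g| .
\end{equation}
To see this, change variables. The two differences are the Fourier transforms at $(k,\eta)$ of $v(Je^{-ik\zeta}-1)$ and $g\rho J(e^{-ik\zeta}-1)$, and $k\zeta$ is bounded in $\G^{s_0}$.

\subsection{Estimates for the velocity}

\begin{lemma}\label{lem:vel}
For $\gamma\in\{0,s/2\}$,
\begin{align}
 \|d\,\widehat{\chi\varphi}\|_\gamma&\lesssim\|\widehat h/d\|_\gamma\lesssim(qt)^{-1}N_\gamma,\label{E1}\\
 \|p\,\widehat{\chi\varphi}\|_{\gamma-s}&\lesssim q^{-1}t^{-\kappa}N_\gamma,\label{E2}\\
 \|k\,\widehat{\chi\varphi}\|_{\gamma-s}&\lesssim q^{-1}t^{-2}N_\gamma .\label{E3}
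\end{align}
\end{lemma}

\begin{proof}
Near the boundary $\varphi=\tilde\varphi$, so \eqref{eq:ell} gives
\begin{equation}\label{rep}
 \varphi=\K_t\big(h-\nabla_t\cdot(EU)\big),\qquad U:=\chi\nabla_t\varphi .
\end{equation}
Thus $(1+\mathcal T)U=\chi\nabla_t\K_th$, where $\mathcal TU=\chi\nabla_t\K_t\nabla_t\cdot(EU)$. By Lemma~\ref{lem:green}, the kernel of $\mathcal T$ in frequency space is bounded by $\ee(\sigma)$.

The operator $1+\mathcal T$ is bounded below on $L^2$, uniformly in $t$. Indeed, for any $U$ let $v=-\K_t\nabla_t\cdot(EU)$ and $\Phi=(1+\mathcal T)U=U-\chi\nabla_tv$. Then
\[
 L_tv+\nabla_t\cdot(E\nabla_tv)=-\nabla_t\cdot(E\Phi).
\]
Testing with $v$ produces no boundary terms and gives $\|\nabla_tv\|_{L^2}\lesssim\|\Phi\|_{L^2}$. Hence $\|U\|_{L^2}\lesssim\|\Phi\|_{L^2}$.

For a constant $P\geq1$, the weight $A_P=(P+p)^\gamma e^{\lambda(P+p)^s}$ is comparable to $p^\gamma A$. The quantity $\sup|A_P/A_P'-1|$, taken over $\xi$, $q$ and $t$ at fixed $\sigma$, tends to zero as $P\to\infty$ and is at most $Ce^{C|\sigma|^s}$. By dominated convergence and Young's inequality, $A_P\mathcal TA_P^{-1}-\mathcal T$ tends to zero in operator norm, uniformly in $q$ and $t$. Fixing $P$ large, we conclude that
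\[
 \|\widehat U\|_\gamma\lesssim\|\widehat{\chi\nabla_t\K_th}\|_\gamma\lesssim\|\widehat h/d\|_\gamma .
\]
The first inequality in \eqref{E1} now follows from \eqref{rep} and Lemma~\ref{lem:green}.

For $|k|\leq t$ we have $1+|k|\leq\min\{d,2t\}$, while $n'\lesssim d+t(1+|\sigma|)$. So \eqref{transfer} gives
\begin{equation}\label{T}
 \big\|\low\,qt\,d^{-1}(\widehat{\tilde h}-\widehat h)\big\|_\gamma\lesssim\|w_1\widehat g\|_\gamma .
\end{equation}
Where $d\geq t^{1/4}$, we use $qt/d\leq2w_1$ and $\|w_1\widehat h\|_\gamma\lesssim N_\gamma$. Where $d\leq t^{1/4}$, we use $qt/d\lesssim w_2$ and \eqref{T}. This proves the second inequality in \eqref{E1}.

Let $\mathcal C=\{d\leq t^{1/4},\ p\leq t^{5/4}\}$. Outside $\mathcal C$ we have $p/(td)\lesssim t^{-\kappa}p^s$, so there \eqref{E2} follows from \eqref{E1}. On $\mathcal C$ we have $p^{1-s}\leq t^{5/4-\kappa}$ and $|k|\leq2t^{1/4}$. By \eqref{transfer} and Lemma~\ref{lem:green},
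\[
 |\widehat{\chi\varphi}|\leq\ee_0*|\widehat{\tilde h}|+t^{-3/4}\,\ee*|\widehat{\chi\varphi}|\qquad\text{on }\mathcal C .
\]
In the first convolution $n'\preceq t^{1/4}$, so $q\preceq t^{-5/4}w_2'$. The second is controlled by \eqref{E1}. Thus $\|q\mathbf 1_{\mathcal C}\widehat{\chi\varphi}\|_\gamma\lesssim t^{-5/4}N_\gamma$, which proves \eqref{E2}. Estimate \eqref{E3} follows from the other two, because $t|k|\leq d+p$.
\end{proof}

Put $\bb=q|\widehat{b_1}|+|\widehat{b_2}|$. Since $q|\eta|+|k|\leq qp$, the lemma yields
\begin{equation}\label{b}
 \|d\,\bb\|_{\gamma-1}\lesssim t^{-1}N_\gamma,\qquad
 \|\bb\|_{\gamma-s}\lesssim t^{-\kappa}N_\gamma,\qquad
 \|q\widehat{b_2}\|_{\gamma-s}\lesssim t^{-2}N_\gamma .
\end{equation}

\subsection{Energy estimates}

We call a quantity \emph{acceptable} if it is $O\big(t^{-\kappa}(1+N_0)N_{s/2}^2\big)$.

\begin{lemma}\label{lem:en1}
The function $\mathcal E_1=\|w_1\widehat g\|_0^2$ satisfies $\dot{\mathcal E}_1\geq2\dot\lambda\|w_1\widehat g\|_{s/2}^2$ up to an acceptable error.
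\end{lemma}

\begin{proof}
Let $W=Aw_1$, which we also regard as a Fourier multiplier. The derivative of $A$ gives the main term. Since $\partial_t(n/t)\leq|\eta|/t^2$, we have $\partial_t\log w_1\geq-|\eta|/(tn)$, whose contribution is acceptable by \eqref{key}. It remains to estimate the terms of \eqref{eq:g}.

Consider first $b\cdot\nabla v$, with $b$ at frequency $\xi'$ and $v$ at frequency $\sigma$. Here either $v=\omega_*+f^0\circ\Theta_t$, whose gradient has transform bounded by $\ee$, or $v=g$ and we retain only the region $p(\sigma)\leq p'$. By \eqref{tri} and \eqref{key},
\begin{align*}
 w_1\big(|l|\,|\widehat{b_1}(\xi')|+(1+|\vartheta|)|\widehat{b_2}(\xi')|\big)
 &\preceq\Big(1+\frac{d'}{n}\Big)\bb(\xi')+qt^{3/4}|\widehat{b_2}(\xi')|\\
 &\preceq\big(1+t^{1-\kappa}(p')^{s-1}d'\big)\bb(\xi')+qt^{3/4}|\widehat{b_2}(\xi')| .
\end{align*}
By \eqref{b}, the norm $\|\cdot\|_{-s/2}$ of the last expression is $O(t^{-\kappa}N_{s/2})$. Also $\|\widehat g\|_{-1}\lesssim N_0$, because $n\lesssim qtp$. So \eqref{young0} and \eqref{young} show that these terms, paired with $W^2g$, are acceptable.

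Next let $\beta$ be $b$ or $(0,V)$, and put $\bb_\beta=q|\widehat{\beta_1}|+|\widehat{\beta_2}|$. The function
\[
 \mathsf c=(1+t^{1-\kappa}d)\,\bb_\beta
\]
satisfies $\|\mathsf c\|_{-1}\lesssim t^{-\kappa}N_0$ in the first case, by \eqref{b}, and $\mathsf c\leq t^{-\kappa}\ee$ in the second. In particular,
\begin{equation}\label{div}
 \|\diver\beta\|_{L^\infty}\lesssim\|p\,\bb_\beta\|_{L^1}\lesssim t^{-\kappa}(1+N_0).
\end{equation}
Hence $\int(\beta\cdot\nabla Wg)\,Wg$ is acceptable, and we are left with the commutator $[W,\beta\cdot\nabla]g$. We now place $\beta$ at frequency $\sigma$ and $g$ at frequency $\xi'$. We have
\[
 |A-A'|\preceq(p')^{s-1}\max\{A,A'\},\qquad |w_1-w_1'|\leq w_1'\,\frac{d(\sigma)}{n},\qquad |\xi'\cdot\widehat\beta(\sigma)|\leq p'\,\bb_\beta(\sigma).
\]
Together with \eqref{key}, these give
\[
 |W-W'|\,|\xi'\cdot\widehat\beta(\sigma)|\preceq\max\{A,A'\}\,w_1'\,(p')^s\,\mathsf c(\sigma).
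\]
By \eqref{young0} and \eqref{young}, this settles the case $\beta=(0,V)$, and the case $\beta=b$ in the region $p(\sigma)\leq p'$. In the remaining region we bound the two terms of the commutator separately. The term with $W$ was treated in the previous paragraph, with the names of the frequencies exchanged. The term with $W'$ is at most $(p\,\bb)*|W\widehat g|$, and is acceptable by \eqref{div}.
\end{proof}

The second energy must also absorb the linear term due to $\omega_*'$. For this we use a bounded increasing weight and a short period, following Zillinger \cite{Zil}. Fix $\chi_*\in\G^{s_*}$, compactly supported in $I$, depending only on $u_*$ and equal to one on $\supp\omega_*'$. Put $\tilde h_1=\chi_*\tilde h$ and $\tilde h_2=\tilde h-\tilde h_1$. Let $\Lambda=\exp\arctan(t-\eta/k)$ for $k\neq0$ and $\Lambda=1$ for $k=0$, and define
\[
 \mathcal E_2=\|\low\,\Lambda w_2\widehat{\tilde h}_1\|_0^2+M\|\low\,\Lambda w_2\widehat{\tilde h}_2\|_0^2 .
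\]

\begin{lemma}\label{lem:en2}
Suppose that $k_0$ is large, depending only on $u_*$ and $s_1$, and that $M$ is large. Then there is $c>0$ such that, for $t\notin\Z$, one has $\dot{\mathcal E}_2\geq c\dot\lambda\|\low\,w_2\widehat{\tilde h}\|_{s/2}^2$ up to an acceptable error. At integer times $\mathcal E_2$ can only jump upward.
\end{lemma}

\begin{proof}
The statement about jumps is clear, and the derivative of $A$ gives the main term. For $k=0$ the weight $w_2$ increases. For $k\neq0$, the identity $w_2=t^{-1/4}w_1^2/q$ gives
\[
 \partial_t\log w_2\geq-\frac{2|\eta|}{tn}-\frac1{4t}.
\]
The first term is acceptable by \eqref{key}. If $n\leq t/2$, then $|\eta|\geq t/2\geq n$, so the second term is dominated by the first. If $n\geq t/2$, then $w_2^2/t\leq4t^{-3/2}w_1^2$, and the second term is acceptable by \eqref{T}.

By \eqref{euler} and \eqref{stress},
\[
 \tilde h_t=-\omega_*'\tilde\varphi_z-Q,\qquad Q=\chi_0(\mathcal P_2R_1+\partial_z\mathcal P_1R_2),\qquad R_j=\chi^2\big(S_j[\phi]-S_j[\phi^0]\big).
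\]
For $|k|\leq t$, estimates \eqref{key} and \eqref{transfer} give
\[
 w_2|\widehat Q|\leq qt^{7/4}\big(\ee*|\widehat{R_1\circ\Theta_t}|+t^{-s}p^s\,\ee*|\widehat{R_2\circ\Theta_t}|\big).
\]
Let $(X,Y)=(\chi\nabla_t\tilde\varphi)\circ\Theta_t$ and $(X^0,Y^0)=(\chi\nabla_t\phi^0)\circ\Theta_t$. By \eqref{old}, \eqref{chain} and Lemma~\ref{lem:vel},
\[
 |\widehat{X^0}|\leq t^{-2}\ee,\quad |\widehat{Y^0}|\leq t^{-1}\ee,\quad
 \|\widehat X\|_\gamma+\|\widehat Y\|_\gamma\lesssim\frac{N_\gamma}{qt},\quad
 \|\widehat X\|_{\gamma-s}\lesssim\frac{N_\gamma}{qt^2}.
\]
Now $R_1\circ\Theta_t=\alpha^{-1}(XY^0+X^0Y+XY)$. Likewise, $R_2\circ\Theta_t$ is a sum of products of two of these four functions, at least one of which is $X$ or $Y$. By \eqref{young0} and \eqref{product},
\[
 t\,\|\widehat{R_1\circ\Theta_t}\|_{-s/2}+\|\widehat{R_2\circ\Theta_t}\|_{s/2}\lesssim q^{-1}t^{-2}(1+N_0)N_{s/2}.
\]
Therefore $\|\low\,w_2\widehat Q\|_{-s/2}\lesssim t^{-1/4-s}(1+N_0)N_{s/2}$, and the same holds for $\chi_*Q$. As $1/4+s\geq\kappa$, these terms are acceptable.

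Finally, $\partial_t\log\Lambda\geq k^2/d^2$. Hence the derivative of $\Lambda$ contributes at least $2e^{-\pi}(\Gamma_1^2+M\Gamma_2^2)$, where
\[
 \Gamma_j=\big\|\low\,|k|d^{-1}w_2\widehat{\tilde h}_j\big\|_0 .
\]
The term $\omega_*'\tilde\varphi_z$ enters only the equation for $\tilde h_1$. Apply Lemma~\ref{lem:green} with $\chi_1=\omega_*'$ to $\tilde h_1$ and to $\tilde h_2$. Only multiples $k$ of $k_0$ occur, and for these
\[
 \frac{Aw_2}{A'w_2'}\,\frac{|k|}{(d')^2}\leq\frac{(1+|\vartheta|)^3e^{2|\vartheta|^s}}{k_0}\,\frac{|k|}{d}\,\frac{|k|}{d'}\qquad\text{when }l=0 .
\]
So this term contributes at most $k_0^{-1}\Gamma_1(C_*\Gamma_1+C\Gamma_2)$ in absolute value. The constant $C_*$ depends only on $u_*$ and $s_1$, because $\tilde h_1$ is supported in $\supp\chi_*$ and $s\leq s_1<s_*$. We take $k_0\geq e^\pi C_*$, and then $M$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
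For large $T$, let $u^T$ be the solution determined by $g(T)=G/J(T)$. Then $\av{\tilde h(T)}=\rho\av G=0$, so this datum is compatible with the circulations of $u_*$. For $k\neq0$, \eqref{key} gives $w_1\leq qp/|k|$ and $w_2\leq qp^2/k^2$. By \eqref{transfer}, $|\widehat{\tilde h}(T)|\leq\ee*|\widehat G|$ for $|k|\leq T$. It follows that $N_0(T)\leq C[G]_q$.

The sum $\mathcal E=\mathcal E_1+\mathcal E_2$ is comparable to $N_0^2$. As long as $f$ is supported in $\T\times I_1$, Lemmas~\ref{lem:en1} and~\ref{lem:en2} give
\[
 \dot{\mathcal E}\geq\big(c\,t^{-(1+\kappa)/2}-Ct^{-\kappa}(1+N_0)\big)N_{s/2}^2 .
\]
Since $\kappa>1$, the right side is nonnegative if $N_0$ is bounded and $t$ is large. By \eqref{b}, the transverse velocity $b_2+V$ is $O(t^{-2}(1+N_0))$ over $I_1$. The support of $\nabla\omega$ is transported and lies in $\T\times I_0$ at time $T$, and $f$ vanishes between this support and the boundary. A continuity argument backward from $T$ now yields $t_0$ and $C$, independent of $T$, $q$ and $G$, such that
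\begin{equation}\label{apriori}
 N_0(t)\leq C[G]_q,\qquad \supp f(t)\subset\T\times I_1\qquad\text{for }t_0\leq t\leq T .
\end{equation}
On this interval, \eqref{E1} gives
\[
 \|u^T-u^0\|_{L^2}^2=-\int\tilde h\tilde\varphi\,dz\,dy=-\int h\,\chi\varphi\,dz\,dy\lesssim(qt)^{-2}[G]_q^2 .
\]

Now fix $q$. Since $\|\widehat g\|_{-1}\lesssim N_0$ and $p\geq|\xi|/q$, the functions $g(t)$, and hence $f(t)$, are bounded in $\G^s$ uniformly in $t$ and $T$. By \eqref{eq:g} and \eqref{b}, $g_t=O(t^{-\kappa})$ uniformly. A subsequence of $u^T$ thus converges to a solution $u$ on $[t_0,\infty)$ with the same bounds, and $g(t)\to G$. This solution is regular, with profile $F^0+G$. It extends smoothly to $[0,t_0]$, where \eqref{close} follows from the inequality
\[
 \Big|\frac{d}{dt}\|u-u^0\|_{L^2}\Big|\leq\|\nabla u^0\|_{L^\infty}\|u-u^0\|_{L^2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:uniform}
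If $u^0=u_*$, then $\zeta=V=0$ and $g=f$. In this case the constants depend on $u_*$ only through the position of $I_0$ in $I$ and Gevrey bounds for $\alpha^{\pm1}$, $\rho^{\pm1}$ and $\omega_*'$. If $\omega_*'/\delta$ ranges over a bounded set of $\G^{s_*}$, with supports in $I_0$, then $C_*=O(\delta)$. So one can take $k_0=1$ for small $\delta$.
\end{remark}

\section{Construction of mixing solutions}\label{sec:construction}

In this section, integrals and $L^2$ norms on $\T\times I$ refer to the area element $\rho\,dz\,dy$, and all objects have period $2\pi/k_0$ in $z$. Fix $M>0$. A family $\nu=(\nu_{z,y})$ of probability measures on $[-M,M]$, indexed by $\T\times I$, is \emph{adapted} to a profile $F$ if it is weakly continuous, has mean $\omega_*(y)+F(z,y)$, and satisfies
\begin{equation}\label{harnack}
 \nu_{z',y}\leq e^{L|z-z'|}\,\nu_{z,y}
\end{equation}
for some constant $L$. We denote its variance by $v(z,y)$ and set $\mathcal V(\nu)=\int v$.

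\begin{lemma}\label{lem:split}
Let $\nu$ be adapted to a smooth profile $F$. There is a trigonometric polynomial $a(z,y)$ in $z$, with coefficients in $\G^{s_*}$ compactly supported in $I$, with the following property. For every large $q\in k_0\Z$ there is a family $\nu'$ adapted to $F+a\cos(qz)$ such that
\[
 \av{\nu'}=\av\nu,\qquad \mathcal V(\nu')\leq\mathcal V(\nu)-c\,\mathcal V(\nu)^2 ,
\]
where $c>0$ depends only on $M$ and $|\Omega|$.
\end{lemma}

\begin{proof}
If $v\equiv0$, take $a=0$. Otherwise, note that $v$ is continuous and equals $\min_m\int(w-m)^2d\nu(w)$. By \eqref{harnack}, it is Lipschitz in $z$, and $\{v>0\}=\T\times O$ for an open set $O$. We approximate $v/(5M)$ uniformly on a large compact subset of $\T\times O$ and cut off in $y$. This gives a function $a$ of the stated form, compactly supported in $\T\times O$, with
\[
 |a|\leq\frac{v}{4M},\qquad \|a\|_{L^2}\geq\frac{\|v\|_{L^2}}{8M}.
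\]
Let $m=\omega_*+F$, and define signed measures by
\[
 \tau_{z,y}=\frac av\,(w-m)\,\nu_{z,y},\qquad e_y=\av{\cos(qz)\,\tau_{z,y}},\qquad
 \nu'_{z,y}=\nu_{z,y}+\cos(qz)\,\tau_{z,y}-e_y ,
\]
with $\tau=0$ outside the support of $a$. The measure $\tau_{z,y}$ has mass zero and first moment $a$, and $|\tau_{z,y}|\leq\nu_{z,y}/2$. If $q$ exceeds the degree of $a$, then $e_y$ has zero mass and zero first moment. Thus $\nu'$ is weakly continuous, has mass one and mean $m+a\cos(qz)$, and satisfies $\av{\nu'}=\av\nu$.

By \eqref{harnack}, $|\tau_{z',y}-\tau_{z,y}|\leq C|z-z'|\,\nu_{z,y}$. Translating $z$ by $\pi/q$ in the definition of $e_y$, and using \eqref{harnack} again, we get $|e_y|\leq Cq^{-1}\nu_{z,y}$ for all $z$. Hence $\nu'\geq\nu/4$ for large $q$. So $\nu'$ consists of probability measures, and $|\nu'_{z',y}-\nu'_{z,y}|\leq C_q|z-z'|\,\nu'_{z,y}$, which gives \eqref{harnack} for $\nu'$.

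The total second moment is unchanged. Therefore
\[
 \mathcal V(\nu)-\mathcal V(\nu')=\|m+a\cos(qz)\|_{L^2}^2-\|m\|_{L^2}^2\longrightarrow\tfrac12\|a\|_{L^2}^2\qquad\text{as }q\to\infty .
\]
Since $\|v\|_{L^2}^2\geq\mathcal V(\nu)^2/|\Omega|$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:real}
Let $u^0$ be a regular solution, let $\nu$ be adapted to its profile, and let $\eps>0$. There is a Yudovich solution $u$ with the circulations of $u_*$ and the following properties.
\begin{enumerate}
\item $\|u(t)-u^0(t)\|_{L^2}\leq\eps/(1+t)$ for all $t\geq0$.
\item $f(t)$ converges in $L^2$ to a function $F$ as $t\to\infty$.
\item For every $H\in C(\R)$, one has $H(\omega(t))\wto\int H\,d\av\nu_y$ as $t\to\infty$. In particular, the distribution of $\omega(t)$ is the average of $\nu$ over $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Starting from $u^0$ and $\nu^0=\nu$, we construct regular solutions $u^j$, with profiles $F^j$ and adapted families $\nu^j$. Given $u^j$, choose $B_j\geq1$ such that
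\[
 \|\nabla\omega^i(t)\|_{L^2}\leq B_j(1+t)\qquad\text{for }i\leq j\text{ and }t\geq0 .
\]
Let $a$ be given by Lemma~\ref{lem:split}, and let $G=a\cos(qz)$. For large $q$ we have $|k|\geq q/2$ and $p\leq C+|\eta|$ on the support of $\widehat G$. Thus $\av G=0$, and $[G]_q$ is bounded independently of $q$. By Lemma~\ref{lem:main}, for $q$ large enough there is a regular solution $u^{j+1}$ with profile $F^j+G$ and
\begin{equation}\label{step}
 \|u^{j+1}(t)-u^j(t)\|_{L^2}\leq\frac{2^{-j-1}\eps}{B_j(1+t)} .
\end{equation}
We take $\nu^{j+1}$ from Lemma~\ref{lem:split}. Then $\av{\nu^j}=\av\nu$ for all $j$, and $\mathcal V_j:=\mathcal V(\nu^j)$ decreases to zero.

Each $\omega^j(t)$ is a rearrangement of $\omega_*+F^j$. Hence $|\omega^j|\leq M$, and $\|\omega^j(t)\|_{L^2}^2+\mathcal V_j$ is independent of $j$ and $t$. Moreover, $\omega^j$ is constant on each boundary component, and all the $u^i$ have the same circulations. Integrating by parts and using \eqref{step}, we find, for $i>j$,
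\[
 \Big|\int_\Omega(\omega^i-\omega^j)\,\omega^j\Big|\leq\|u^i-u^j\|_{L^2}\|\nabla\omega^j\|_{L^2}\leq2^{-j}\eps .
\]
Consequently,
\[
 \|\omega^i(t)-\omega^j(t)\|_{L^2}^2\leq\mathcal V_j-\mathcal V_i+2^{1-j}\eps\qquad\text{for all }t\geq0 .
\]
So $\omega^j$ converges in $L^2$, uniformly on $[0,\infty)$, to the vorticity of a Yudovich solution. Summing \eqref{step} gives (i). The uniform convergence gives (ii), with $F=\lim F^j$.

It suffices to prove (iii) for $H$ with Lipschitz constant one. If $v_j$ is the variance of $\nu^j$, then
\[
 \Big|H(\omega_*+F^j)-\int H\,d\nu^j\Big|\leq v_j^{1/2},
\]
and the right side tends to zero in $L^2$. Averaging in $z$ gives $\av{H(\omega_*+F)}=\int H\,d\av\nu_y$. For every $\Psi\in L^2$, the Riemann--Lebesgue lemma shows that $\Psi(x-ty,y)$ converges weakly to $\av\Psi$. We apply this to $\Psi=H(\omega_*+F)$ and use (ii). The last assertion follows because $\int_\Omega H(\omega(t))$ is constant.
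\end{proof}

\section{Attainable end states. Proof of Theorems~\ref{thm:main} and~\ref{thm:young}.}\label{sec:ends}

\begin{proof}[Proof of Theorem~\ref{thm:young}]
The steady flow $u_*$ is regular, with profile zero. The family $\nu_X$ does not depend on $z$, so it is adapted to this profile. We apply Proposition~\ref{prop:real} with $u^0=u_*$. The resulting solution has the energy of $u_*$, since the energy is conserved and $u(t)\to u_*$ in $L^2$.
\end{proof}

To pass from Casimirs to Young measures we use a theorem of Kellerer \cite{Kel}; see \cite[Section~3.1]{BHS} for a short proof. \emph{Let $\mu,\mu'$ be compactly supported probability measures on $\R$ with $\int H\,d\mu\leq\int H\,d\mu'$ for all convex $H$. Then there are probability measures $\pi_w$, defined for $w$ in a set of full $\mu$-measure, such that $\pi_w$ has mean $w$, $\int\pi_w\,d\mu(w)=\mu'$, and $W_1(\pi_w,\pi_{w'})\leq|w-w'|$.} Here $W_1$ is the Wasserstein distance.

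\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (iii) implies (ii). Convex Casimirs are conserved and weakly lower semicontinuous, so (ii) implies (i).

Assume (i), and apply Kellerer's theorem to the distributions $\mu$ and $\mu'$ of $\omega_*$ and $g$ under normalized area. The Lipschitz map $w\mapsto\pi_w$ extends continuously to the support of $\mu$, which is the range of $\omega_*$. The extended measures have mean $w$ and are supported in the essential range of $g$. Hence $\nu_X=\pi_{\omega_*(X)}$ satisfies the hypotheses of Theorem~\ref{thm:young}. The average of $\nu_X$ over $\Omega$ is $\mu'$, so the corresponding solution has vorticity in $\mathcal R(g)$. This proves (iii).

If this orbit is precompact, then $\omega(t)\to\omega_*$ strongly, and so $\omega_*\in\mathcal R(g)$.
\end{proof}

Corollary~\ref{cor:mix} follows by taking for $u_*$ the Couette flow of vorticity $c$, or the circular flow of speed $\frac c2|X|+|X|^{-1}$.

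\section{Approximation by mixing data. Proof of Theorem~\ref{thm:dense}.}\label{sec:dense}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We first replace $g$ by a smooth function and a field of measures. Let $\{\beta_i\}$ be a finite partition of unity on $\overline\Omega$ by positive functions in $\G^{s_*}$, each constant near $\partial\Omega$. Let $\mu_i$ be the distribution of $g$ under the probability measure with density proportional to $\beta_i$. Set
\[
 \mu_X=\sum_i\beta_i(X)\,\mu_i,\qquad g_1(X)=\int w\,d\mu_X(w)=\sum_i\beta_i(X)\,\frac{\int\beta_ig}{\int\beta_i}.
\]
The average of $\mu_X$ over $\Omega$ is the distribution of $g$. Since the $\beta_i$ are positive and $g$ is nonconstant, no $\mu_X$ is a point mass. Hence $\|g_1\|_{L^2}<\|g\|_{L^2}$.

We can make $\|g_1-g\|_{L^2}$ as small as we wish. Indeed, $g\mapsto g_1$ is a contraction in $L^2$, so it suffices to check this for continuous $g$. Take a nonnegative partition in which one function is supported in a thin neighborhood of $\partial\Omega$ and equals one near $\partial\Omega$, while the others have small supports. Then mix it slightly with the constant partition to make it positive. We fix the partition so that
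\begin{equation}\label{choice}
 \|g_1-g\|_{L^2}+\big(\|g\|_{L^2}^2-\|g_1\|_{L^2}^2\big)^{1/2}<\eps .
\end{equation}

Let $u_*$ be the symmetric flow with vorticity $c+\delta\av{g_1}$ and with the circulation of $u_c$ along the chosen boundary component. For small $\delta$ it is admissible. By Remark~\ref{rem:uniform}, Lemma~\ref{lem:main} applies with $k_0=q=1$, $u^0=u_*$ and $G=\delta(g_1-\av{g_1})$, and its constants do not depend on $\delta$. Since $[G]_1=O(\delta)$, we obtain a regular solution $u^\delta$ with profile $G$. Its initial vorticity is $c+\delta g^\delta$, where $g^\delta$ is a rearrangement of $g_1$.

We claim that $g^\delta\to g_1$ in $L^2$ as $\delta\to0$. For $t\geq t_0$, estimates \eqref{apriori} and \eqref{b} give $|b|\leq C\delta t^{-\kappa}$ and $|\nabla(\omega_*+f)|\leq C\delta$. By \eqref{eq:g}, $f(t_0)=G+O(\delta^2)$. For $0\leq t\leq t_0$ and a test function $\Psi$, equations \eqref{euler} and \eqref{close} give
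\[
 \frac{d}{dt}\int\rho f\,\Psi\,dz\,dy=\int(\omega_*+f-c)\,\{\phi,\Psi\}\,dz\,dy=O(\delta^2).
\]
Thus $g^\delta$ converges weakly to $g_1$. The $L^2$ norms are equal, so the convergence is strong.

Let $\nu_X$ be the image of $\mu_X$ under $w\mapsto c+\delta w$. This family is adapted to $G$, with \eqref{harnack} following from the positivity of the $\beta_i$. We apply Proposition~\ref{prop:real} to $u^\delta$ and $\nu$, with a tolerance $\eps'$. The resulting solution has initial vorticity $c+\delta g'$ with $g'\in\mathcal R(g)$, and it converges weakly to $c+\delta\av{g_1}$. Its orbit is not precompact, because $\|\av{g_1}\|_{L^2}<\|g\|_{L^2}$.

For fixed $\delta$, property (i) of the proposition shows that $g'$ converges weakly to $g^\delta$ as $\eps'\to0$. Hence $\|g'-g^\delta\|_{L^2}^2\to\|g\|_{L^2}^2-\|g_1\|_{L^2}^2$. By \eqref{choice} and the claim, $\|g'-g\|_{L^2}<\eps$ when $\delta$, and then $\eps'$, are small enough.
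\end{proof}

\section{Further remarks and extensions}\label{sec:remarks}

\begin{remark}
The power of $t$ in \eqref{rate} cannot be improved for our solutions when $\omega_*\notin\mathcal R(g)$. In this case the limit $F$ in Proposition~\ref{prop:real} is not zero. Choose a test function $\Psi$ with $\int F\Psi\neq0$, and put $\Psi_t=\Psi(x-ty,y)$. Then $\int_\Omega(\omega(t)-\omega_*)\Psi_t$ has a nonzero limit, while $\|\nabla\Psi_t\|_{L^2}=O(t)$. Integrating by parts, we get $\liminf_{t\to\infty}t\|u(t)-u_*\|_{L^2}>0$.
\end{remark}

Theorem~\ref{thm:dense} is a density statement in the limit of small amplitude, and it falls short of genericity. The rounding idea of \cite{EFN} shows what a proof of genericity in $L^\infty$ would amount to. Let $\Xi_t$ denote the particle flow of a solution.

\begin{proposition}
There is a residual subset of $L^\infty(\Omega)$ on which the following holds. The vorticity orbit is precompact in $L^2$ if and only if $\{\theta\circ\Xi_t^{-1}:t\in\R\}$ is precompact for every $\theta\in L^2(\Omega)$.
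\end{proposition}

\begin{proof}
Let $B$ range over a countable family of sets whose indicators span a dense subspace of $L^2$. Let $\mathcal U_B$ consist of the functions whose essential ranges on $B$ and on $\Omega\setminus B$ are disjoint. This set is open. It is dense, because it contains $\omega_0+\eps\mathbf 1_B$ whenever $\omega_0$ is finitely valued and $\eps>0$ is small. If $\omega_0\in\bigcap_B\mathcal U_B$, then $\mathbf 1_B=H_B(\omega_0)$ for a Lipschitz function $H_B$, and so $\mathbf 1_B\circ\Xi_t^{-1}=H_B(\omega(t))$. Precompactness therefore passes from the vorticity to each $\mathbf 1_B$. It passes to every $\theta$ because composition with $\Xi_t^{-1}$ is a linear isometry. The converse is immediate.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:green}}\label{app:green}

On the $k$th mode, $\K_t$ is conjugate to $\K_0$ by multiplication by $e^{ikty}$, so we may take $t=0$. Let $(r_-,r_+)$ be the range of $r$. Let $r_<$ and $r_>$ be the smaller and the larger of $r(y)$ and $r(y')$. The kernel of $\K_0$ with respect to $dy'$ is
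\[
 K_k(y,y')=-\frac{\sinh|k|(r_<-r_-)\,\sinh|k|(r_+-r_>)}{|k|\sinh|k|(r_+-r_-)}\quad(k\neq0),\qquad
 K_0(y,y')=\max\{r(y)-r(y'),0\}.
\]
Put $K(y,\tau)=\chi_1(y)K_k(y,y-\tau)\chi_2(y-\tau)$. For $k\neq0$, expanding the hyperbolic sines writes $|k|K_k$ as a combination, with bounded coefficients, of $e^{-|k||\tau|R_0}$ and three terms $e^{-|k|R_j}$. Here $R_0=(r(y)-r(y-\tau))/\tau$, and all four functions $R_j$ belong to $\G^{s_*}$ and have a positive lower bound on the support of $K$. For $\ell\geq0$, the function $e^{-\ell w}$ is holomorphic and bounded by $e^{-c\ell}$ on a fixed complex neighborhood of their ranges. Composing, we obtain
\[
 |\partial_y^N\partial_\tau^jK(y,\tau)|\leq C^{N+1}N!^{1/s_*}\,(1+|k|)^{j-1}e^{-c|k||\tau|}\qquad\text{for }\tau\neq0,\ j\leq2,\ N\geq0 .
\]
This bound also holds for $k=0$. Since $K$ is continuous across $\tau=0$, the distribution $(1+k^2-\partial_\tau^2)\partial_y^NK$ is a measure of mass at most $C^{N+1}N!^{1/s_*}$. Optimizing in $N$ gives
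\[
 |\widehat K(\vartheta,\eta')|\leq\frac{Ce^{-|\vartheta|^{s_*}/C}}{1+k^2+(\eta')^2}.
\]
The kernel of $\chi_1\K_0\chi_2$ in frequency space is a constant multiple of $\widehat K(\eta-\eta',\eta')$, and the lemma follows.\qed

\end{document}
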